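\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title{Hamilton cycles in a random graph with given degrees:\\ a sharp criterion and an almost linear time algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\pr{\text{P}}
\def\ex{\text{E}}
\def\eps{\varepsilon}
\def\de{\delta}
\def\vol{\operatorname{vol}}
\def\Bin{\operatorname{Bin}}
\def\si{\par\smallskip\noindent}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\maketitle
{\center\small Mathematics Subject Classifications: 05C80, 05C45, 05C85, 60C05\par}
{\center\small Keywords: random, sparse graphs, degrees, Hamilton cycles, 2-factors, algorithms\par}

\begin{abstract}
We consider a random graph with given degrees, all at least three, whose moments are bounded.
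Apart from a borderline case, the sign of an explicit function of one variable decides whether
the graph is Hamiltonian. When it is, we find a Hamilton cycle in time $n^{1+o(1)}$. In particular
this running time is attained for a random graph with $cn$ edges and minimum degree at least three,
for every $c>3/2$.
\end{abstract}

\section{Introduction}

By the work of P\'osa~\cite{Po} and of Koml\'os and Szemer\'edi~\cite{KS}, the only obstacle to a
Hamilton cycle in the random graph $G(n,m)$ is, with high probability (whp), a vertex of degree below
two. This suggests that a linear number of edges should suffice once small degrees are ruled out.
Robinson and Wormald~\cite{RW} confirmed this for random $d$-regular graphs, $d\ge3$, and Frieze,
Jerrum, Molloy, Robinson and Wormald~\cite{FJMRW} gave a polynomial time algorithm for them. Both
results rest on the second moment of the number of Hamilton cycles.

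For irregular graphs the main test case has been $G^{(3)}(n,m)$, the uniformly random graph with $n$
vertices, $m\sim cn$ edges and minimum degree at least $3$. Bollob\'as, Cooper, Fenner and
Frieze~\cite{BCFF} proved that it is whp Hamiltonian for large $c$. Frieze and Pittel~\cite{FP}
showed that the endpoint sets produced by P\'osa's rotations are almost linear in size for
$c>2.66\ldots$. They set the goal of bringing $c$ down to $3/2$ and of finding the cycle in time
$n^{1+o(1)}$. Frieze~\cite{F14} gave an algorithm with running time $n^{3/2+o(1)}$ for $c\ge10$, and
Frieze and Haber~\cite{FH} achieved $n^{1+o(1)}$ for sufficiently large $c$. Anastos and
Frieze~\cite{AF} proved Hamiltonicity for $c>2.66\ldots$. The related problem for the $k$-core of the
random graph process was solved by Krivelevich, Lubetzky and Sudakov~\cite{KLS} for $k\ge15$ and by
Anastos~\cite{An} for $k\ge4$.

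Behind these questions stands a general one. For which degree sequences $\mathbf d$ is
$G_{\mathbf d}$, the uniformly random simple graph with degrees $\mathbf d$, likely to be Hamiltonian?
Minimum degree $3$ is not enough. Let $0.8n$ vertices have degree $3$, and let the others, forming a
set $S$, have degree $10$. A cubic vertex with $j\ge2$ neighbors in $S$ must use $j-1$ of its edges
to $S$. Whp these demands add up to about $0.42n$, while $S$ can accept only $0.4n$ edges of a cycle.
Cooper, Frieze and Krivelevich~\cite{CFK} gave sufficient conditions for Hamiltonicity of
$G_{\mathbf d}$. The work closest to ours is that of Johansson~\cite{Jo}. For minimum degree at least
$4$, and under two conditions on the tail of $\mathbf d$, he reduced the question to the evaluation of
a parameter that measures obstructions of the kind just described.

We give an explicit answer, valid down to minimum degree $3$, together with an almost linear time
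algorithm. Throughout, $\mathbf d=(d_1,\dots,d_n)$ has an even sum $2m$, and we assume that
\begin{equation}\label{ass}
\min_v d_v\ge3,\qquad \sum_v d_v^{\,j}=O(n)\ \text{ for each fixed }j,\qquad
\frac{|\{v:d_v=j\}|}{n}\to\pr(D=j)
\end{equation}
for a random variable $D$. Let $\mu=\ex[D]$, and let $\hat D$ have the distribution
$\pr(\hat D=j)=(j+1)\pr(D=j+1)/\mu$.

\begin{Theorem}\label{Thm}
For $t\in[0,1]$ introduce $f(t)=\pr\bigl(\Bin(\hat D,t)\le1\bigr)$ and
\begin{equation}\label{Phi}
\Phi_D(t)=\ex\Bigl[\bigl(2-\Bin(D,f(t))\bigr)^+\Bigr]-2\,\pr\bigl(\Bin(D,t)\ge3\bigr),
\end{equation}
so that $\Phi_D(0)=\Phi_D(1)=0$.
\begin{enumerate}[(i)]
\item If $\Phi_D(t)<0$ for all $t\in(0,1)$, then whp $G_{\mathbf d}$ is Hamiltonian. Moreover, a
randomized algorithm whp finds a Hamilton cycle in time $n^{1+o(1)}$.
\item If $\Phi_D(t)>0$ for some $t$, then whp every cycle of $G_{\mathbf d}$ misses $\Omega(n)$ vertices.
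\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{Cor}
Let $\varphi(x)=\ex[x^D]$. If $\varphi'''$ is log-concave on $(0,1)$, then case (i) holds.
In particular, whp a Hamilton cycle can be found in time $n^{1+o(1)}$
\begin{enumerate}[(a)]
\item in $G^{(3)}(n,m)$, whenever $m/n\to c\in(3/2,\infty)$;
\item in $G_{\mathbf d}$, whenever all degrees belong to $\{d,d+1\}$ for a fixed $d\ge3$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
Part (a) is the goal stated in~\cite{FP}. The function $\Phi_D$ comes from Salez's
formula~\cite{Sa} for the size of a largest 2-matching, and (ii) is an immediate consequence of that
formula. The new assertion is (i). We do not treat the borderline case, in which $\Phi_D\le0$ has a
zero in $(0,1)$, nor degree sequences with power law tails.
\end{Remark}

Like earlier algorithms, ours finds a 2-factor and then merges its cycles. The difficulty is that
finding the 2-factor requires looking at the whole graph, which seems to leave no randomness for the
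merging. We overcome this by \emph{pinning}. A sparse random set of edges is forced into or out of the
2-factor, and we take the cheapest 2-factor $F$ that obeys these orders. Pinning an edge to the value
it already has does not change $F$, and pinned edges can be rewired freely. It follows that a switching
changes the probability of the pair (graph, $F$) by a factor $n^{0.003}$ at most. The pair therefore
behaves almost as if $F$ had been planted and the other edges added at random afterwards. This lets us
dispense with P\'osa's sets altogether.

The stability inequality just described has the form of the definition of differential
privacy~\cite{DMNS}. Growing two trees of alternating paths until they meet is an old device, see
Frieze~\cite{F88}. Lemma~\ref{two} is a crude relative of estimates of Kim and Wormald~\cite{KW}.
The passage from exponential weights to dual variables in Lemma~\ref{odd} is familiar from the random
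assignment problem, see Mordant~\cite{Mo}. A log-concavity condition like that of
Corollary~\ref{Cor} was found for matchings by Bordenave, Lelarge and Salez~\cite{BLS}.

Section 2 derives an expansion property from the sign of $\Phi_D$. Section 3 constructs $F$, and
Section 4 turns it into a Hamilton cycle. Section 5 bounds the running time, and Section 6 proves
the corollary.

\section{Tutte's condition holds with room to spare}

We use Bollob\'as' pairing model~\cite{Bo}. Vertex $v$ owns $d_v$ points, and a uniformly random
pairing of the $2m$ points defines a multigraph. Conditioned on being simple it is $G_{\mathbf d}$.
By \eqref{ass} it is simple with probability bounded away from zero~\cite{Ja}. So an event of
probability $o(1)$ in the pairing model has probability $o(1)$ for $G=G_{\mathbf d}$.

Let $\Delta$ be the maximum degree. By \eqref{ass}, $\Delta=n^{o(1)}$. Put
$$
r=\bigl\lceil(\ln n/\ln\Delta)^{1/2}\bigr\rceil,\quad\text{so that}\quad r\to\infty,\qquad
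\Delta^{O(r)}=n^{o(1)}.
$$
For a vertex set $A$, let $e(A)$ be the number of edges it spans, and $\vol(A)$ its total degree.
The letter $C$ denotes constants independent of $n$. By H\"older's inequality,
\begin{equation}\label{vol}
\vol(A)\le Cn\,(|A|/n)^{0.99}.
\end{equation}

\begin{Lemma}\label{basic}
There is $\alpha\in(0,1/2)$, and for each $\beta>0$ there is $\gamma>0$, such that whp $G$ has the
following properties.
\begin{enumerate}[(i)]
\item If $|A|\le\alpha n$ then $e(A)\le1.05|A|$.
\item No connected subgraph on at most $5r$ vertices has more edges than vertices, and only $n^{o(1)}$
vertices lie on cycles of length at most $5r$.
\item If $\beta n\le|A|\le n/2$ then at least $\gamma n$ edges leave $A$.
\item If $S,T$ are disjoint and $|S|\ge\beta n$, then at least $\gamma n$ edges meet $S\cup T$ without
joining $S$ to $T$.
\end{enumerate}
\end{Lemma}

{\bf Proof of Lemma \ref{basic}.} Any $j\le n$ given pairs are present with probability at most $n^{-j}$.

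(i) Let $|A|=s=xn$ and $j=\lfloor1.05s\rfloor+1$. By \eqref{vol}, $A$ spans $j$ or more edges with
probability at most $\bigl(e\vol(A)^2/(2jn)\bigr)^j\le(Cx^{0.98})^j$. There are at most $(e/x)^s$ sets
$A$. For small $\alpha$ the sum $\sum_{s\le\alpha n}(Cx^{0.029})^s$ tends to $0$.

(ii) The expected number of minimal offending subgraphs is at most $\Delta^{O(r)}/n$. The expected
number of cycles of length at most $5r$ is at most $\Delta^{O(r)}$.

(iii), (iv) Color the vertices by $A,A^c$, or by $S,T,(S\cup T)^c$. Call an edge proper if it is not
one of those counted in the assertion. Let $a_i$ be the fraction of the points that have color $i$,
and let ${\cal H}=-\sum_ia_i\ln a_i$. Since $d_v\ge3$, we have $\prod_v\sum_ia_i^{d_v/3}\le1$.
Expanding the product, we see that at most $e^{2m{\cal H}/3}$ colorings have the given fractions.
By Stirling's formula, a given coloring has fewer than $\gamma n$ improper edges with probability at most
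$\exp(-m{\cal H}+\kappa n+o(n))$, where $\kappa\to0$ as $\gamma\to0$. In (iv) this event also forces
$|\vol(S)-\vol(T)|\le2\gamma n$. So in both cases, for small $\gamma$, the entropy ${\cal H}$ is bounded
below in terms of $\beta$. There are polynomially many choices of $(a_i)$, and the union bound
finishes the proof.\qed
\si

Let $\nu(G)$ be the largest number of edges in a subgraph of maximum degree at most $2$. We use the
following theorem of Salez~\cite{Sa}, the case $b=2$ of his formula for $b$-matchings, written in our
notation. \emph{Suppose that graphs $G_n$, with a bounded ratio of edges to vertices, converge locally
to the Galton--Watson tree whose root has $D$ children and whose other vertices have $\hat D$ children.
Here $D$ is any nonnegative integer variable with finite positive mean. Then}
\begin{equation}\label{salez}
\frac{\nu(G_n)}{|V(G_n)|}\to1-\frac12\max_{0\le t\le1}\Phi_D(t).
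\end{equation}
For $G_{\mathbf d}$ the local convergence holds in probability, and hence so does \eqref{salez}.
A cycle has at most $\nu(G)$ vertices, so Theorem \ref{Thm}(ii) follows. From now on we assume that
$\Phi_D<0$ on $(0,1)$.

For disjoint vertex sets $S,T$ introduce
$$
\de(S,T)=2|S|+\sum_{v\in T}\bigl(d_{G-S}(v)-2\bigr).
$$
In a subgraph of maximum degree at most $2$, the total degree of $T$ is at most $2|T|+\de(S,T)$.
Hence, in every graph,
\begin{equation}\label{weak}
2|V(G)|-2\nu(G)\ge-\de(S,T).
\end{equation}

\begin{Lemma}\label{room}
There is $\eta>0$ such that whp $\de(S,T)\ge\eta|S|$ for all disjoint $S,T$.
\end{Lemma}

{\bf Proof of Lemma \ref{room}.} {\it Case} $|S|\le\alpha n/3$. The worst $T$ consists of all
$v\notin S$ with $d_{G-S}(v)\le1$. Each of them has at least two neighbors in $S$, so
Lemma \ref{basic}(i) forces $|T|\le2|S|$. Also $2-d_{G-S}(v)$ is at most the number of neighbors of $v$
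in $S$, less one. Therefore
$$
\de(S,T)\ge2|S|-\bigl(e(S\cup T)-|T|\bigr)\ge0.85|S|.
$$

{\it Case} $|S|>\alpha n/3$. Choose such a pair with the least $\de(S,T)$. Let $a_1$ edges meet $T$ but
not $S$, and let $a_2$ edges meet $S$ but not $T$. By Lemma \ref{basic}(iv), $a_1+a_2\ge\gamma n$. We
perturb $G$ in two ways, with a small fixed $\eps>0$.

Form $G_1$ by deleting each edge independently with probability $\eps$. Whp this lowers $\de(S,T)$ by
at least $\eps a_1-o(n)$.

Form $G_2$ by subdividing each edge independently, $j$ times with probability $(1-\eps)\eps^j$,
$j\ge0$. Add to $T$ all new vertices adjacent to $S$. Subdividing one of the $a_2$ edges lowers $\de$ by
at least $1$, and subdividing any other edge leaves it unchanged. So whp $\de$ drops by at least
$\eps a_2-o(n)$.

The graphs $G_1,G_2$ converge locally, in probability, to Galton--Watson trees as in \eqref{salez}.
For $G_1$ the degree is $D_1=\Bin(D,1-\eps)$. For $G_2$ the degree $D_2$ equals $2$ with probability
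$\mu\eps/(2-2\eps+\mu\eps)$, and is distributed as $D$ otherwise. Whp $G_2$ has at most $2n$ vertices.
Applying \eqref{salez} and \eqref{weak} to both graphs and adding, we get whp
\begin{equation}\label{pert}
2\de(S,T)\ge\eps\gamma n-n\bigl(\max\Phi_{D_1}+2\max\Phi_{D_2}\bigr)-o(n).
\end{equation}
It remains to show that $\max\Phi_{D_i}=o(\eps)$ as $\eps\to0$.

Write $p_j=\pr(D_i=j)$. Then $p_0+p_1=O(\eps^2)$ and $p_2=O(\eps)$. Clearly
$\Phi_{D_i}(0)=2p_0+p_1$. At $t=1$ we have $f(1)=(p_1+2p_2)/\ex[D_i]=O(\eps)$. The identity
$(2-y)^+=2-y+(y-2)^+$ then gives $\Phi_{D_i}(1)=2p_0+p_1+O(\eps^3)$. So both values are $O(\eps^2)$.
As $D$ has all moments, $\Phi_{D_i}(t)$ is a smooth function of $(\eps,t)$, including at the boundary.
Hence, uniformly in $t$,
$$
\Phi_{D_i}(t)=\Phi_D(t)+\eps\psi_i(t)+O(\eps^2),
$$
with $\psi_i$ continuous and $\psi_i(0)=\psi_i(1)=0$. Since $\Phi_D<0$ on $(0,1)$, the maximum is
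$o(\eps)$. Fixing a small $\eps$ in \eqref{pert}, we obtain $\de(S,T)\ge\eps\gamma n/3$.\qed

\section{A 2-factor with randomly pinned edges}

Set
$$
k=\lceil n^{0.1}\rceil,\qquad p=n^{-0.001},\qquad K=n^{0.003}.
$$
The algorithm has five steps. We describe three of them now.
\si
{\bf Step 1.} Choose a uniformly random set $R$ of $k$ edges, and put $H=G-R$.
\si
The ends of these edges are called \emph{terminals}. If they are not distinct, the algorithm fails.
Let $b(v)=1$ for a terminal and $b(v)=2$ for any other vertex. A \emph{fractional factor} is a function
$x:E(H)\to[0,1]$ such that
\begin{equation}\label{deg}
\sum_{e\ni v}x_e=b(v)
\end{equation}
for all $v$, loops being counted twice. It is a \emph{factor} if its values are $0$ and $1$, and then we
identify it with its support $F$. In this case $F\cup R$ is a 2-factor of $G$.

A \emph{pinning} $\xi$ assigns values $0$ or $1$ to some edges of $H$, their number being $|\xi|$. We
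call $\xi$ \emph{admissible} if, for every ball of radius $r$ in $H$, it extends to a function
$x:E(H)\to[0,1]$ that satisfies \eqref{deg} at all vertices of the ball. A restriction of an admissible
pinning is admissible, and so is any pinning that agrees with a fractional factor. Let
$Z(H)=\sum p^{|\xi|}$, the sum being over admissible $\xi$.
\si
{\bf Step 2.} Choose an admissible $\xi$ with probability $p^{|\xi|}/Z(H)$.
\si
{\bf Step 3.} Give the edges of $H$ independent exponential weights $w_e$ of mean $1$. Let $F$ be the
factor of least weight among those that agree with $\xi$.
\si
These steps fail if there is no admissible pinning, or no such factor. Note that they do not look at how
$R$ pairs up the terminals. Since removing pins preserves admissibility,
\begin{equation}\label{dom}
\pr(\text{$j$ given edges all receive a value in Step 2})\le(2p)^j.
\end{equation}

\begin{Lemma}\label{exists}
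Whp Steps 1--3 succeed.
\end{Lemma}

{\bf Proof of Lemma \ref{exists}.} Fix a simple graph $G$ with the properties of Lemmas \ref{basic}
and \ref{room}. Whp the edges of $R$ are at distance more than $2r$ from each other, and from all
cycles of length at most $5r$. Then the subgraph of $H$ induced by a ball of radius $r$ is either a tree
with at most one terminal, or is unicyclic with no terminal. Start from the terminal, or from the cycle
with all its edges set to $1$, or else from the center, and work outwards. Each new vertex has at least
two undecided edges, so \eqref{deg} can be met throughout the ball. Thus the empty pinning is
admissible, and Step 2 succeeds.

Call an edge \emph{pinned} if it has a value under $\xi$ or belongs to $R$, in which case its value is
$1$. By \eqref{dom}, any $j$ edges are all pinned with probability at most $(3p)^j$. There are at most
$n(e\Delta)^s$ connected sets of $s$ vertices. For fixed $\eps>0$, the expected number of connected sets
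$Y$, $|Y|\ge r$, that meet more than $\eps|Y|$ pinned edges is therefore at most
$n\sum_{s\ge r}(n^{o(1)}p^{\eps})^s=o(1)$. Using also Lemma \ref{basic}(ii), we may assume:
\begin{enumerate}[(A)]
\item a connected set $Y$ with $|Y|\ge r$ meets $o(|Y|)$ pinned edges;
\item a connected set $Y$ with $|Y|<r$ that contains a cycle meets no pinned edge.
\end{enumerate}

Let $G^*$ be $G$ without its pinned edges. Let $g(v)$ be $2$ minus the number of edges at $v$ pinned to
$1$. By admissibility $g\ge0$. We need a spanning subgraph of $G^*$ with degrees $g$. Suppose that there
is none. By Tutte's theorem~\cite{Tu}, there are disjoint $S,T$ with
\begin{equation}\label{tutte}
\de^*(S,T):=g(S)-g(T)+\sum_{v\in T}d_{G^*-S}(v)\le q-2.
\end{equation}
Here $q$ is the number of \emph{odd} components of $G^*-S-T$, those components $U$ for which $g(U)$ plus
the number of edges of $G^*$ from $U$ to $T$ is odd. (We have used that $\de^*-q$ has the parity of
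$\sum_vg(v)$, which is even.) We first simplify the pair $(S,T)$.

Suppose that an odd component is bipartite, with sides $A,B$. Let $g'(v)$ be $g(v)$ minus the number of
edges of $G^*$ from $v$ to $T$. Then $g'(A)\ne g'(B)$, say $g'(A)>g'(B)$. Moving $A$ into $T$ and $B$
into $S$ changes $\de^*$ by $g'(B)-g'(A)\le-1$, and $q$ by $-1$. So we may assume that every odd
component contains a cycle.

Discard a largest odd component, if there is one. Let $Q$ be the union of the remaining ones, and $q'$
their number. Each has at most $n/2$ vertices, and
\begin{equation}\label{viol}
\de^*(S,T)<q'.
\end{equation}
Let $T_0=\{v\in T:d_{G-S}(v)=2\}$. Remove from $T$ and $T_0$ those vertices of $T_0$ that have neither a
pinned edge nor a neighbor in $Q$. This does not change $\de^*$, and every unpinned edge leaving a
component of $Q$ still ends in $S\cup T$. Both sides of \eqref{viol} are additive over the components of
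the subgraph of $G$ induced by $Y:=S\cup T\cup Q$. Passing to one of them, we may assume that $Y$ is
connected and nonempty. Let $P$ be the number of pinned edges that meet $Y$, and let
$X=S\cup(T\setminus T_0)$. We claim that
\begin{equation}\label{XY}
|X|\le C\de(S,T),\qquad |Y|\le C(|X|+P).
\end{equation}

Split $T\setminus T_0$ into $T_-$, where $d_{G-S}\le1$, and $T_+$, where $d_{G-S}\ge3$. By
Lemma \ref{room}, $|T_-|\le2|S|$ and
$$
\de(S,T)\ge\de(S,T_-)+|T_+|\ge\eta|S|+|T_+|.
$$
This gives the first inequality.

For the second, suppose that $|Y|\le\alpha n$. At least $|T_0|-2P$ unpinned edges join $T_0$ to $Q$.
So at least $\frac12(3|Q|-2P+|T_0|-2P)$ unpinned edges meet $Q$, and all of them lie in $Y$. In addition,
each vertex of $T_0$ has a neighbor in $S$. Hence
$$
1.05|Y|\ge e(Y)\ge\tfrac32\bigl(|Y|-|X|\bigr)-2P,
$$
and $|Y|\le4|X|+5P$. Now suppose that $|Y|>\alpha n$ and $|X|\le\eps n$, with $\eps$ a small constant.
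Since $|T_0|\le\vol(S)$, two applications of \eqref{vol} show that $\vol(S\cup T)\le C\eps^{0.9}n$.
Then $|Q|\ge\alpha n/2$, so some union of components of $Q$ has size between $\alpha n/2$ and $n/2$.
At most $\vol(S\cup T)+P$ edges leave this union. For small $\eps$ this contradicts (A) and
Lemma \ref{basic}(iii). So $|X|>\eps n$, and \eqref{XY} is proved.

Clearly $\de(S,T)\le\de^*(S,T)+2P$. So \eqref{viol} and \eqref{XY} give
\begin{equation}\label{last}
|Y|\le C\bigl(\de^*(S,T)+3P\bigr)\le C(q'-1+3P).
\end{equation}

{\it Case} $|Y|\ge r$. Of the $q'$ disjoint cycles in $Y$, at most $|Y|/r$ are longer than $r$. The
others are at mutual distance more than $2r$, by Lemma \ref{basic}(ii). Their $r$-neighborhoods within
$Y$ are disjoint, and each has at least $r$ vertices. So $q'\le2|Y|/r$. By (A), $P=o(|Y|)$. This
contradicts \eqref{last}.

{\it Case} $|Y|<r$, $q'\ge1$. By Lemma \ref{basic}(ii) and (B), $q'=1$ and $P=0$. Again this
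contradicts \eqref{last}.

{\it Case} $|Y|<r$, $q'=0$. Now $\de^*(S,T)<0$. By additivity we may assume that $S\cup T$ is connected
in $G^*$, so that it lies in a ball of radius $r$ in $H$. Take the function $x$ that admissibility
provides for this ball, and sum it over the unpinned edges at the vertices of $T$. We get
$g(T)\le g(S)+\sum_{v\in T}d_{G^*-S}(v)$, that is $\de^*(S,T)\ge0$. Contradiction.\qed

\section{The pinned factor behaves like a planted one}

We return to the pairing model, and condition on the set of $2k$ points covered by $R$, assuming that
they belong to distinct vertices. Then $R$ is a uniformly random pairing of these points, $H$ is a
uniformly random pairing of the other points, and the two are independent.

\begin{Lemma}\label{Z}
If $H$ has a fractional factor, and $H'$ is obtained by re-pairing the points of at most three pairs of
$H$, then $Z(H')\le2Z(H)$.
\end{Lemma}

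{\bf Proof of Lemma \ref{Z}.} Let $W$ be the set of vertices involved. Distances from $W$ are the same
in $H$ and $H'$. By \eqref{dom}, the pinnings of $H'$ that give no value to any edge within distance
$2r$ of $W$ contribute at least $(1-p\Delta^{O(r)})Z(H')\ge Z(H')/2$ to $Z(H')$. Each of them is
admissible for $H$. Indeed, a ball whose center is farther than $r$ from $W$ is the same in both graphs.
Any other ball meets no pinned edge, and there we can use the fractional factor of $H$.\qed
\si

Let $L(H,F)$ be the probability that Steps 2--3, applied to $H$, return $F$. A \emph{switching} replaces
two pairs $\{a,b\},\{c,d\}$, both in $F$ or both outside $F$, by $\{a,c\},\{b,d\}$. The new pairs belong
to the factor if and only if the old ones did.

\begin{Lemma}\label{smooth}
If $(H',F')$ is obtained from $(H,F)$ by a switching, then $L(H',F')\ge L(H,F)/K$.
\end{Lemma}

{\bf Proof of Lemma \ref{smooth}.} Suppose that $\xi$ and $w$ produce $F$. Define a pinning $\xi'$ of
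$H'$ by keeping $\xi$ on the unchanged edges, and giving the two new edges their value in $F'$. It agrees
with $F'$, so it is admissible. Keep the weights of the unchanged edges.

Take a factor of $H'$ that agrees with $\xi'$, and undo the switching. We obtain a factor of $H$ that
agrees with $\xi$, and that agrees with $F$ on the two old edges. Its weight exceeds that of $F$ by the
same amount as the weight of the factor we took exceeds that of $F'$. So $F'$ is optimal for $\xi'$,
whatever the weights of the two new edges are.

At most four pinnings $\xi$ that agree with $F$ give the same $\xi'$, and $|\xi'|\le|\xi|+2$. By
Lemma \ref{Z}, $L(H',F')\ge(p^2/8)L(H,F)$.\qed
\si

Condition on the success of Steps 2--3 and on the set $I$ of points covered by $F$. Let $J$ be the set
of the remaining points of $H$. Every vertex owns $d_v-2\ge1$ points of $J$, so $n\le|J|\le2m$. Suppose
that some pairs of $H$ have been revealed. Let $y$ be an unrevealed point, and let there be $N$ other
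unrevealed points in its class, $I$ or $J$. For any two of them, a switching is a bijection between the
outcomes in which $y$ is paired with the first and those in which it is paired with the second. By
Lemma \ref{smooth}, for each such point $y'$ the conditional probability satisfies
\begin{equation}\label{step}
\frac1{KN}\le\pr(y\text{ is paired with }y')\le\frac KN.
\end{equation}
This is all that we use about Steps 2--3 in the rest of the section.

The components of $F$ are $k$ paths, whose ends are the terminals, and some cycles.

\begin{Lemma}\label{shape}
Whp $F$ has at most $n^{0.004}$ cycles, every component has total degree (in $G$) at most $n^{0.904}$,
and every path has more than $n^{0.6}$ edges.
\end{Lemma}

{\bf Proof of Lemma \ref{shape}.} Reveal the pairs of $F$ one by one. Each time, at most one partner
closes a cycle. By \eqref{step} the expected number of cycles is $O(K\ln n)$.

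Next start afresh, and follow $F$ from a given vertex in a given direction. By \eqref{step}, each move
reaches a terminal with probability at least $k/(2Kn)$. So whp every component has
$O(Kn(\ln n)^2/k)$ vertices. Each of the first $n^{0.6}$ moves reaches a terminal with probability at
most $2kK/n$. So the expected number of paths with at most $n^{0.6}$ edges is
$O(k^2Kn^{-0.4})=o(1)$.\qed
\si

Now condition on $F$, and assume that it has these properties. We also assume that it has no loops or
multiple edges, since otherwise $G$ is not simple. An \emph{alternating cycle} is a cycle of $H$ whose
edges are alternately in and out of $F$. To \emph{flip} it is to take its symmetric difference with the
current factor. Put $h=\lceil0.503\log_2n\rceil$.

\begin{Lemma}\label{grow}
Suppose that at most $n^{0.51}$ pairs in $J$ have been revealed. Let ${\cal E}$ be a set of at most
$n^{0.004}$ vertex-disjoint edges of $F$, whose ends have no revealed point in $J$. Let ${\cal B}$ be a
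set of at most $n^{0.005}$ components of $F$, including all cycles and all components that meet
${\cal E}$. Then whp, revealing at most $n^{0.51}$ further pairs, we can find an alternating cycle $A_e$
through each $e\in{\cal E}$, so that:
\begin{enumerate}[(i)]
\item besides $e$, the cycle $A_e$ has exactly $2h$ edges in $F$;
\item these $2h|{\cal E}|$ edges lie on distinct paths of $F$, none of which is in ${\cal B}$;
\item along $F$, they are at distance at least $n^{0.6}-1$ from the terminals.
\end{enumerate}
\end{Lemma}

{\bf Proof of Lemma \ref{grow}.} At each vertex choose one point of $J$, its \emph{outlet}. We treat the
edges $e=uv$ of ${\cal E}$ in turn. For each we grow two binary trees of depth $h$, rooted at $u$ and
$v$. A vertex is \emph{touched} if it is an end of an edge of ${\cal E}$, or a node of a tree grown so
far, or has a revealed point in $J$.

A node $x$ of depth less than $h$ is expanded as follows. If its outlet is already revealed, we abandon
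$x$. Otherwise we reveal the partner of the outlet, which belongs to a vertex $z$, the \emph{landing
vertex}. We abandon $x$ if $z$ or one of its $F$-neighbors was touched before, or if $z$ is within
distance $n^{0.6}$ of a terminal along $F$. In the remaining case the two $F$-neighbors of $z$ become
the children of $x$. Thus all nodes are distinct vertices.

When both trees are grown, we try to close. Up to $2^{h-3}$ times, we take a leaf (a node of depth $h$)
of the first tree whose outlet is unrevealed, and reveal its partner. We stop if this is the outlet of a
leaf of the second tree. The two root-to-leaf paths, the closing edge and $e$ then form a closed
alternating walk $A_e$, which satisfies (i) and (iii). Its components are added to ${\cal B}$.

Altogether at most $3\cdot2^h|{\cal E}|\le n^{0.51}$ pairs are revealed. So by \eqref{step} each
revelation hits a given unrevealed point with probability between $1/(2mK)$ and $2K/n$.

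{\it The trees survive.} A given outlet is hit as a partner with probability at most $2Kn^{-0.49}$. The
landing vertices that make us abandon a node have total degree $n^{0.7+o(1)}$, so one of them is hit at a
given expansion with probability at most $n^{-0.29}$. Hence each of the $2^h$ potential leaves of a tree
exists, and has an unrevealed outlet when closing begins, with probability at least $1-n^{-0.28}$. By
Markov's inequality, whp this holds for at least half of the potential leaves of every tree.

{\it The trees are joined.} In that case at least $2^{h-2}$ leaves of each tree stay available during
closing. All attempts fail with probability at most
$$
\exp\bigl(-2^{h-3}\,2^{h-2}/(2mK)\bigr)=\exp\bigl(-\Omega(n^{0.003})\bigr).
$$

{\it The components are distinct.} At all times $|{\cal B}|+2h\le n^{0.006}$. Fix a potential leaf in
each of the two trees. There are $2h$ landing vertices on the way to them. By Lemma \ref{shape}, the
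probability that one of these falls in a component in ${\cal B}$, or in the component of an earlier one,
is at most
$$
2h\cdot n^{0.006}\cdot n^{0.904}\cdot2K/n\le n^{-0.086}.
$$
Given this, the two leaves are joined during closing with probability at most $2K/n$. Summing over the
$4^h\le4n^{1.006}$ pairs of leaves and over $e\in{\cal E}$, we get $o(1)$. So whp (ii) holds, and in
particular the $A_e$ are vertex-disjoint cycles.\qed
\si
{\bf Step 4.} Let ${\cal E}$ contain one edge from each cycle of $F$, and let ${\cal B}$ be the set of
these cycles. Apply Lemma \ref{grow} and flip all the $A_e$. Call the resulting factor $F_1$.
\si
Each cycle of $F$ is cut once, and each path at most once. The ends of an opened cycle are joined to
pieces of paths, and each such piece leads to a terminal. So $F_1$ has no cycles: it consists of $k$
paths.

We have not yet looked at the pairing $R$, so it is still uniform. Revealing its pairs one by one, we
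see that the 2-factor $F_1\cup R$ has $\sum_{j\le k}1/(2j-1)$ cycles in expectation. Whp it has at most
$(\ln n)^2$ cycles. To merge them we use the following observation.

\begin{Lemma}\label{two}
Let $\rho,\sigma$ be pairings of the same $2\ell$ points, and let $\pi$ be a uniformly random pairing.
With probability at least $1/(2\ell-1)$, both $\pi\cup\rho$ and $\pi\cup\sigma$ are single cycles.
\end{Lemma}

{\bf Proof of Lemma \ref{two}.} Choose the pairs of $\pi$ one by one. When $2j\ge4$ points remain, a
given one has $2j-1$ possible partners. At most two of them close a cycle in one of the two unions. So
the probability is at least $\prod_{j=2}^{\ell}(2j-3)/(2j-1)$.\qed
\si
{\bf Step 5.} In each cycle of $F_1\cup R$ mark one path of $F_1$, uniformly at random. On each marked
path choose $\lceil(\ln n)^5\rceil$ vertex-disjoint edges of $F$ whose ends have no revealed point in
$J$, and let ${\cal E}$ be the set of all these edges. Let ${\cal B}$ consist of the components of $F$
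that were cut in Step 4 or that meet a marked path. Apply Lemma \ref{grow}. Go through the cycles $A_e$
in turn, and flip $A_e$ whenever this merges all the cycles of the current 2-factor that it meets into a
single cycle.
\si
The edges of ${\cal E}$ can be chosen, because by Lemma \ref{grow}(iii) each path of $F_1$ begins with
at least $n^{0.6}/2$ edges of $F$, while at most $n^{0.51}$ pairs have been revealed. We choose them by
a rule that depends on $R$ only through the set of marked paths. Also $|{\cal B}|=O(hn^{0.004})$, so
Lemma \ref{grow} applies.

\begin{Lemma}\label{merge}
Whp Step 5 ends with a Hamilton cycle.
\end{Lemma}

{\bf Proof of Lemma \ref{merge}.} Condition on $H$, $F_1$, the marked paths and the cycles $A_e$. The
conditional law of $R$ is invariant under permuting the unmarked paths and reversing any of them. We may
therefore fix the number of paths on the cycle through each marked path, and regard these cycles as made
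of the marked paths and of empty \emph{slots}. The unmarked paths are placed in the slots by a uniformly
random bijection, with independent random directions. Let $C^*$ be a cycle with the most slots. It has
at least $k/(\ln n)^2-1$ of them.

Besides $e$, each $A_e$ cuts $2h$ unmarked paths of $F_1$, and these sets of paths are disjoint. When
the turn of $A_e$ comes, first reveal the set of slots that its paths occupy. Only $(\ln n)^{O(1)}$
slots have been revealed before. So with conditional probability at least $1/(2(\ln n)^2)$ this set
includes a slot of $C^*$.

Consider the $2\ell$ points, $\ell=2h+1$, formed by the two ends of $e$ and the two ends of each of these
slots. Let $\rho$ pair the ends of $e$, and the ends of each slot. Let $\sigma$ be the pairing given by
the arcs of the current 2-factor between these points. Neither depends on how the $2h$ paths are placed
within their slots. Flipping $A_e$ replaces $\rho$ by a pairing $\pi$ such that $\pi\cup\rho$ is a single
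cycle. The $2^{2h}(2h)!$ placements correspond bijectively to the pairings $\pi$ with this property. So
by Lemma \ref{two}, $\pi\cup\sigma$ is a single cycle with conditional probability at least $1/(4h+1)$.
In that case the flip is made.

Thus, whatever happened earlier, with probability $\Omega((\ln n)^{-3})$ the edge $e$ and $C^*$ lie on
the same cycle after the turn of $A_e$. Cycles are never split in Step 5. There are at least $(\ln n)^5$
trials for each marked path, so whp every cycle of $F_1\cup R$ ends up merged with $C^*$.\qed
\si

Lemmas \ref{exists}, \ref{shape}, \ref{grow} and \ref{merge} show that, in the pairing model, the
probability that the graph is simple and the algorithm fails is $o(1)$. So whp $G_{\mathbf d}$ is
Hamiltonian. To run the algorithm on a simple graph, we label the edge ends at each vertex at random,
which produces a uniformly random simple pairing.

\section{The running time is almost linear}

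Steps 1, 4 and 5 take time $n^{1+o(1)}$, since each of the $(\ln n)^{O(1)}$ tests in Step 5 takes
linear time.

For Step 2 it suffices to sample $\xi$ within total variation distance $o(1)$. Start with the empty
pinning. Repeatedly choose a random edge and resample its state (no value, $0$ or $1$) from its
conditional distribution given the rest. This distribution depends only on the edges within distance
$2r+1$, and it is computed by $n^{o(1)}$ flow computations of size $n^{o(1)}$. Run a stationary copy of
the chain with the same choices of edges, coupling the updates optimally. An update leaves a
disagreement only if another disagreement is within distance $2r+1$, and then with probability at most
$4p$. So each update multiplies the expected number of disagreements by at most
$1-(1-p\Delta^{O(r)})/|E(H)|$. Hence $n(\ln n)^2$ updates are enough.

Step 3 is a weighted matching problem in a non-bipartite graph. We solve its fractional version by a
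flow computation, and show that little remains to be done.

Let $x$ be the fractional factor of least weight that agrees with $\xi$. It is almost surely unique, and
is an extreme point of the feasible set. Hence its non-integral edges form vertex-disjoint odd cycles, on
which $x_e=1/2$. Let $q$ be the number of these cycles, with $q=0$ if $x$ does not exist. By duality, a
feasible $x$ is optimal if and only if there are numbers $u_v$ such that every unpinned edge $e=ab$
satisfies
\begin{equation}\label{dual}
w_e\ge u_a+u_b\ \text{ if }x_e<1,\qquad w_e\le u_a+u_b\ \text{ if }x_e>0.
\end{equation}

\begin{Lemma}\label{odd}
In the pairing model, $\ex[q]=O(\ln n)$.
\end{Lemma}

{\bf Proof of Lemma \ref{odd}.} Let $Y$ be the vertex set of the odd cycles. On these cycles
$w_{ab}=u_a+u_b$. This is a linear change of variables between their weights and $u=(u_v)_{v\in Y}$,
with Jacobian $2^q$. So the joint density of $(H,\xi,x,u)$ is a constant times
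\begin{equation}\label{dens}
\frac{p^{|\xi|}}{Z(H)}\;2^q\exp\Bigl(-2\sum_{v\in Y}u_v\Bigr)
\prod_{ab:\,x_{ab}=1/2}\mathbf 1\{u_a+u_b\ge0\}\cdot\Gamma.
\end{equation}
Here $\Gamma$ is the probability, over the weights of the integral edges, that $u$ extends to a solution
of \eqref{dual}. It does not depend on how the points of the non-integral edges are paired.

Call an edge of an odd cycle \emph{eligible} if $u\ge0$ at both of its ends. The vertices with $u<0$ are
pairwise non-adjacent on the cycle, so every odd cycle has an eligible edge.

Take three odd cycles, with $\ell_1,\ell_2,\ell_3$ eligible edges, and one eligible edge from each.
Re-pair their six points so that the three cycles become one. The new cycle is odd, and the three new
edges are eligible. The pinning stays admissible, as it agrees with the new fractional factor. By
Lemma \ref{Z}, the density \eqref{dens} drops by a factor $8$ at most. The operation can be undone once
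the three new edges are known.

Give this operation the weight $1/(\ell_1\ell_2\ell_3)$. The total weight of the operations that start
from a given configuration is $\binom q3$. Those that produce a given cycle, with $\ell$ eligible edges,
have total weight at most
$$
\sum_{\ell_1+\ell_2+\ell_3=\ell}\frac{\ell}{\ell_1\ell_2\ell_3}\le3(1+\ln n)^2.
$$
Therefore $\ex\bigl[\binom q3\bigr]\le24(1+\ln n)^2\,\ex[q]$, and the claim follows from Jensen's
inequality.\qed
\si

We may round the weights to multiples of $n^{-5}$. This is the isolation argument of~\cite{MVV}. Fix an
edge $e$, two values for $x_e$ in $\{0,\frac12,1\}$, and all other weights. The best solutions with
these two values of $x_e$ have weights within $n^{-3}$ of each other with probability $O(n^{-3})$. So
whp the optimum is better than the runner-up by at least $n^{-3}$, both among integral and among
half-integral solutions. Rounding then changes neither optimum. Whp all weights are at most $(\ln n)^2$.

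Now delete the pinned edges, and adjust the required degrees to $g(v)\le2$ as before. The fractional
problem is a minimum cost flow problem on the bipartite double cover. Averaging an optimal flow, and
optimal potentials, over the two sheets gives $x$ and a solution $u$ of \eqref{dual}. With polynomially
bounded integer costs, Chen et al.~\cite{CK} find an optimal flow in time $n^{1+o(1)}$. Optimal
potentials are shortest path distances in the residual network, and are found within the same
time~\cite{BNW}.

Finally we pass to a perfect matching problem of size $O(n)$. Replace each vertex $v$ by $g(v)$ copies.
Replace each edge $e=ab$ by two nodes $e_a,e_b$, joined to each other at cost $0$. Join $e_a$ to the
copies of $a$, and $e_b$ to the copies of $b$, at cost $w_e/2$. Perfect matchings correspond to factors
that agree with $\xi$. Give the copies of $v$ the potential $u_v$. Give $e_a$ the potential
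$$
w_e/2-u_a-(w_e-u_a-u_b)^+/2,
$$
and likewise $e_b$. These potentials are dual feasible. Round $x$ by taking alternate edges on each odd
cycle, leaving one vertex of the cycle short by one. By \eqref{dual} this gives a matching of tight
edges that misses only $q$ nodes. Started from this matching and these potentials, Edmonds' primal-dual
algorithm needs $q/2$ searches, each taking time $O(n\ln n)$~\cite{GMG}. By Lemma \ref{odd}, whp
$q\le(\ln n)^2$. This completes the proof of Theorem \ref{Thm}.\qed

\section{Log-concave degree distributions}

{\bf Proof of Corollary \ref{Cor}.} Differentiating the binomial probabilities, we obtain
$$
f'(t)=-\frac{t\,\varphi'''(1-t)}{\mu},\qquad
\Phi_D'(t)=\mu\,|f'(t)|\,\bigl(f(f(t))-t\bigr).
$$
Also $f(0)=1$, $f(1)=0$, and $f(f(t))=O(t^2)$ as $t\to0$. So $\Phi_D$ is initially decreasing. Since
$\Phi_D(0)=\Phi_D(1)=0$, it suffices to show that $f\circ f$ has at most one fixed point in $(0,1)$.

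By hypothesis $(\ln|f'|)''<0$. Hence the Schwarzian derivative
$$
{\cal S}f=(\ln|f'|)''-\tfrac12\bigl((\ln|f'|)'\bigr)^2
$$
is negative on $(0,1)$, and so is ${\cal S}(f\circ f)=({\cal S}f\circ f)(f')^2+{\cal S}f$. This means
that $((f\circ f)')^{-1/2}$ is strictly convex. So $(f\circ f)'$ takes the value $1$ at most twice. By
Rolle's theorem, $f\circ f$ has at most three fixed points in $[0,1]$, and two of them are $0$ and $1$.

For (b) we may pass to a subsequence along which the degree distribution converges. Then
$\varphi'''(x)=x^{d-3}(a+a'x)$ with $a,a'\ge0$, which is log-concave.

For (a), let $D$ be Poisson$(\lambda)$ conditioned to be at least $3$, with $\lambda$ chosen so that
$\ex[D]=2c$. Then $\varphi'''$ is a multiple of $e^{\lambda x}$. Given its degrees, $G^{(3)}(n,m)$ is
distributed as $G_{\mathbf d}$. The probability of a sequence $\mathbf d$ is proportional to
$\prod_v1/d_v!$ times the probability that the pairing model is simple. Without the last factor, the
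degrees would be independent truncated Poisson variables of mean $2m/n$, conditioned on their sum, which
is an event of probability $\Theta(n^{-1/2})$. For independent variables, Chebyshev's inequality shows
that $\sum_v2^{d_v}$ and all the counts $|\{v:d_v=j\}|$ are within $n^{0.9}$ of their means, except with
probability $O(n^{-0.8})$. On such sequences the omitted factor is bounded away from zero. So whp the
degree sequence satisfies \eqref{ass}, and Theorem \ref{Thm} applies.\qed

\begin{Remark}
The algorithm does not need to know $D$. The sign of $\Phi_D$ was used only in Lemma \ref{room}, and
Sections 3--5 apply whenever the conclusion of that lemma holds. It is natural to expect that in the
borderline case, too, whp $G_{\mathbf d}$ is Hamiltonian if it has a 2-factor. Our pins use up part of
the slack in Tutte's condition, so a proof of this would need a further idea.
\end{Remark}

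\end{document}
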